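\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\RR}{\mathcal R}
\newcommand{\step}[1]{\par\medskip\noindent{\bf #1.}\ }
\newcommand{\pf}{\noindent{\bf Proof.}\ }
\newcommand{\finish}{\hfill$\square$\par\medskip}

\begin{document}
\title{\bf Wall Heating in the Vanishing Viscosity Limit\\ of Gas Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When a shock is reflected by a rigid wall, computations with artificial viscosity leave an excess temperature at the wall which does not disappear under mesh refinement. Noh and Menikoff attributed this error to the viscous equations themselves. We prove that this is so for weak shocks in the Navier--Stokes equations of a polytropic gas.

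After rescaling, the reflection is described by a unique eternal solution. Without heat conduction it leaves behind a permanent entropy layer. To leading order, the gas at the wall gains twice the entropy predicted by the Rankine--Hugoniot conditions. With viscosity $\ve$ and heat conductivity $\kappa=O(\ve)$, the convergence to the Euler solution is locally uniform away from the shock if and only if $\kappa/\ve^2\to\infty$.
\end{abstract}

\tableofcontents

\section{Introduction}

Viscous flows are commonly expected to converge to an inviscid flow uniformly on regions where the latter is smooth. Computations have long suggested an exception. After a shock has bounced off a wall, the computed temperature at the wall remains too high, however fine the mesh. This is known as \emph{wall heating}. Noh \cite{N} and Menikoff \cite{M} argued that the error is already present in the differential equations with viscosity. According to the formal analysis in \cite{M}, as the viscosity vanishes the error should shrink in width but keep its height. Noh's remedy was to add heat conduction. For later discussions see \cite{Liou,RRS,Ri}. Two mathematical questions arise.
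\begin{itemize}
\item[(I)] Does the reflection of a fully formed viscous shock produce a permanent error, and how large is it?
\item[(II)] How much heat conduction is needed to remove it?
\end{itemize}
We shall answer both questions for weak shocks.

In Lagrangian coordinates, consider the Navier--Stokes equations
\begin{equation}\label{NS}
v_t-u_x=0,\qquad u_t+p_x=\ve\Big(\frac{u_x}{v}\Big)_x,\qquad
E_t+(pu)_x=\ve\Big(\frac{uu_x}{v}\Big)_x+\kappa\Big(\frac{\theta_x}{v}\Big)_x
\end{equation}
for $U=(v,u,E)$. Given $\gamma>1$, the temperature, pressure and entropy are
\[
\theta=E-\frac{u^2}{2},\qquad p=\frac{(\gamma-1)\theta}{v},\qquad S=\ln(\theta v^{\gamma-1}).
\]
At the wall $x=0$ we require $u=0$ and $\kappa\theta_x=0$. Equivalently, we work on the whole line with solutions that coincide with their mirror image $U^\flat(t,x)\doteq(v,-u,E)(t,-x)$.

Let a shock run toward the wall, into gas at rest. By a choice of units, the state $U_*$ behind it has
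\[
v_*=1,\qquad u_*=-\delta<0,\qquad p_*=1/\gamma .
\]
Set $k\doteq(\gamma+1)/2$, and define the speeds $\lambda_-<0<\lambda_+$ and the states $U_\pm$ by
\begin{equation}\label{states}
\lambda_\pm^2-k\delta\lambda_\pm-1=0,\qquad
v_\pm=1-\frac{\delta}{\lambda_\pm},\qquad u_\pm=0,\qquad p_\pm=p_*+\lambda_\pm\delta .
\end{equation}
For $x\ge0$, the Euler solution in which the shock is reflected at time $t=0$ is
\[
U_0(t,x)=\begin{cases}
U_-&\text{if } t<0,\ x<\lambda_-t,\\
U_+&\text{if } t>0,\ x<\lambda_+t,\\
U_*&\text{otherwise.}
\end{cases}
\]
Notice that for $t>0$ it is constant near the wall.

If $U_\ve$ solves (\ref{NS}), the rescaled function
\begin{equation}\label{resc}
U^\ve(t,x)\doteq U_\ve(t/L,\,x/L),\qquad L\doteq\delta/\ve,
\end{equation}
solves
\begin{equation}\label{RNS}
v_t-u_x=0,\qquad u_t+\sigma_x=0,\qquad E_t+(\sigma u)_x=\nu\delta\Big(\frac{\theta_x}{v}\Big)_x,
\end{equation}
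where $\sigma\doteq p-\delta u_x/v$ and $\nu\doteq\kappa/\ve$. Its entropy satisfies
\begin{equation}\label{ent}
\theta S_t=\delta\frac{u_x^2}{v}+\nu\delta\Big(\frac{\theta_x}{v}\Big)_x .
\end{equation}
Let $P^\pm(x-\lambda_\pm t)$ be the traveling waves of (\ref{RNS}) joining $U_\pm$ on the left to $U_*$ on the right, with velocity $-\delta/2$ at the origin (see Section~\ref{s2}). The incident wave together with its mirror image is
\begin{equation}\label{bar-}
\bar U\doteq P+P^\flat-U_-\,,\qquad P(t,x)=P^-(x-\lambda_-t),\qquad t\le0 .
\end{equation}
We fix a constant $M>0$ and make two assumptions.
\begin{itemize}
\item[{\bf (A1)}] {\it The heat conductivity $\kappa=\kappa(\ve)$ satisfies $0\le\kappa\le M\ve$.}
\item[{\bf (A2)}] {\it The data for $U_\ve$ are assigned at $t=-1$ and are mirror symmetric. After rescaling,
$U^\ve(-L,\cdot)=\bar U(-L,\cdot)+\partial_xg_\ve$, with $\|g_\ve\|_{H^2(\R)}\to0$ as $\ve\to0$.}
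\end{itemize}
The basic case is $g_\ve=0$, where no error at all is introduced at the initial time. Our first theorem describes the reflection and answers (I).

\begin{theorem}\label{t1}
There exists $\delta_0=\delta_0(\gamma,M)>0$ such that the following holds for $0<\delta\le\delta_0$.
\begin{itemize}
\item[(i)] For each $\nu\in[0,M]$, the system (\ref{RNS}) has a unique solution $W^\nu$, defined on all of $\R^2$, such that
\begin{equation}\label{past}
W^\nu(t)-\bar U(t)=\partial_xg(t)\quad\text{for }t\le0,\qquad \lim_{t\to-\infty}\|g(t)\|_{H^2}=0 .
\end{equation}
Under {\bf (A1)-(A2)}, for $\ve$ small the solution $U_\ve$ exists for all $t\ge-1$. If $\kappa/\ve\to\nu$, then $U^\ve\to W^\nu$ uniformly on bounded sets.
\item[(ii)] There is an even function $\Sigma\in H^1(\R)$ such that, as $t\to+\infty$,
\begin{equation}\label{scat}
\sup_{x\ge0}\Big|(u,p,S)\big(W^0(t,x)\big)-(u,p,S)\big(P^+(x-\lambda_+t)\big)-\big(0,0,\Sigma(x)\big)\Big|\to0 .
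\end{equation}
One has $S_+-S_-=\frac{k}{3\theta_*}\delta^3+O(\delta^{7/2})$ and, uniformly in $x$,
\begin{equation}\label{layer}
\Sigma(x)=(S_+-S_-)\big[F(kx)+O(\delta^{1/2})\big],\qquad
F(s)\doteq\frac{3(s\coth s-1)}{\sinh^2s},\quad F(0)=1 .
\end{equation}
Moreover, the final specific volume $v_\infty\doteq v_+e^{\Sigma/\gamma}$ satisfies
\begin{equation}\label{zero}
\lim_{X\to\infty}\int_0^X\big(v_\infty(x)-v_+\big)\,dx=0 .
\end{equation}
\end{itemize}
\end{theorem}

By (\ref{layer}), the particle at the wall gains the entropy $\big(2+O(\delta^{1/2})\big)(S_+-S_-)$, while in the Euler solution it gains $S_+-S_-$. The next theorem follows the layer on the original time scale and answers (II).

\begin{theorem}\label{t2}
Let {\bf (A1)-(A2)} hold, with $0<\delta\le\delta_0$ fixed and $\ve$ small.
\begin{itemize}
\item[(i)] $\displaystyle\sup_{t\ge-1}\|U_\ve(t)-U_0(t)\|_{L^2}\le C\sqrt{\delta\ve}$.
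\item[(ii)] If $\kappa>0$ and $K\subset\{t>-1,\ x\ge0\}$ is a compact set which does not meet the shock, then
$\sup_K|U_\ve-U_0|\le C_{K,\delta}\,(\ve^2/\kappa)^{1/8}$.
\item[(iii)] If $\kappa/\ve^2\to\Lambda\in[0,\infty)$, then, locally uniformly for $t>0$ and $x\in\R$,
\[
(v_\ve,u_\ve,p_\ve)(t,\,\ve x/\delta)\to\big(V(t,x),\,0,\,p_+\big).
\]
Here $V$ is the unique uniformly positive weak solution, with $V-v_+\in L^\infty(\R_+;H^1)$, of
\begin{equation}\label{logd}
V_t=\frac{\Lambda\delta^2}{\gamma}(\ln V)_{xx},\qquad V(0,\cdot)=v_\infty .
\end{equation}
\end{itemize}
In particular, $U_\ve\to U_0$ uniformly on all sets $K$ as in (ii) if and only if $\kappa/\ve^2\to\infty$.
\end{theorem}

\begin{remark}{\rm
The argument in \cite{M} rests on the conservation laws, which only detect the integral of the error. By (\ref{zero}), for a fully formed shock this integral vanishes: the hot layer is exactly balanced by gas which is too cold. The existence of the layer must therefore be deduced from the dynamics of the reflection.}
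\end{remark}

\begin{remark}{\rm
The smallness of $\delta$ is used throughout. Strong shocks and discontinuous data, both present in Noh's original test, are not covered here. Neither are numerical schemes.}
\end{remark}

Section~\ref{s2} contains estimates on the traveling waves, and in Section~\ref{s3} these waves are combined into an approximate solution. The main energy estimate, uniform in time and in $\nu\in[0,M]$, is derived in Section~\ref{s4}. The two theorems are proved in Sections~\ref{s5} and~\ref{s6}. Section~\ref{s7} shows that an entropy layer also forms in the head-on collision of two weak shocks of different strengths.

Convergence away from non-interacting shocks was proved in \cite{GX,HL}. For (\ref{NS}) with a single weak shock see \cite{HW}, where $\kappa/\ve$ is assumed to be bounded above and below. Interacting shocks were treated in \cite{HWWY,LWW} for isentropic flow, and in \cite{SYZ} with artificial viscosity. The extension to the non-isentropic Navier--Stokes equations is left for future study in \cite{LWW}. When $\kappa=0$ the entropy is not damped, and the condition of \cite{SK} fails. In this case constant states were studied in \cite{LZ}. The stability of a weak viscous shock, possibly accompanied by a rarefaction, was obtained only recently \cite{GLWX}. There the shock carries a time dependent shift, and the entropy perturbation is shown to remain small. The limit $\kappa\to0$ with fixed viscosity is studied in \cite{GJ}. A formal expansion for weak shock reflection, whose leading term is the acoustic superposition used below, goes back to Lesser and Seebass \cite{LS}.

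Eternal solutions describing viscous interactions were considered by Serre \cite{Se}. For scalar laws, Bressan, Caravenna and Shen \cite{BCS} construct them from superposed profiles at times tending to $-\infty$, and identify them as limits of rescaled viscous solutions. Section~\ref{s5} uses this scheme, with an energy estimate in place of $L^1$ contraction. That estimate combines several known devices: integrated variables \cite{G,KM}, a monotone weight across the shock \cite{G,KV}, a diffusion wave carrying the excess mass \cite{HM}, and a compensating functional \cite{SK}. As in \cite{GLWX}, the undamped entropy can be controlled because the shock crosses particle paths transversally.

\section{Viscous shock profiles}\label{s2}

In Sections~\ref{s2}--\ref{s5}, the constants $C,c>0$ and those implied by $O(\cdot)$ depend only on $\gamma$ and $M$, and $\delta$ is small. We write $\|\cdot\|$ and $\|\cdot\|_s$ for the norms in $L^2(\R)$ and $H^s(\R)$.

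Let $\lambda=\lambda_\pm$. A function of $\xi=x-\lambda t$ which tends to $U_*$ at $+\infty$ solves (\ref{RNS}) if
\begin{equation}\label{tw}
v=1-\frac{u+\delta}{\lambda},\qquad \sigma=p_*+\lambda(u+\delta),\qquad
\theta+\frac{\nu\delta\theta'}{\lambda v}=\theta_*+\frac{p_*(u+\delta)}{\lambda}+\frac{(u+\delta)^2}{2}.
\end{equation}
Insert $(\gamma-1)\theta=v\sigma+\delta u'$ in the last equation and set $u=-\delta z$. By (\ref{states}) we find
\begin{equation}\label{zode}
\frac{\nu\delta}{\lambda v}\,z''+b\,z'=kz(1-z),\qquad b\doteq1+\nu\Big(1-\frac{\sigma}{\lambda^2v}\Big).
\end{equation}
Define
\[
z_0(\xi)\doteq\frac{1}{1+e^{-\omega\xi}},\qquad \omega\doteq\frac{k}{1+\nu(1-1/\gamma)} .
\]

\begin{lemma}\label{l21}
For $\lambda=\lambda_\pm$ and $\nu\in[0,M]$, the equation (\ref{zode}) has a solution $z=z^\pm$ increasing from $0$ to $1$, with $z(0)=1/2$, which depends continuously on $\nu$. It satisfies
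\[
|\partial_\xi^i(z-z_0)|\le C\delta e^{-c|\xi|},\qquad |\partial_\xi^{i+1}z|\le Cz',\qquad 0\le i\le5 .
\]
If $\nu=0$, then $z^\pm=z_0$ and $\omega=k$.
\end{lemma}

\pf The last statement is immediate. In general, regard $\mu=\nu\delta$ as an independent parameter and, for $\mu\neq0$, write (\ref{zode}) in the fast variable $\xi/\mu$:
\[
\dot z=\mu f,\qquad \dot f=\lambda v\big(kz(1-z)-bf\big),\qquad \dot\delta=\dot\nu=0 .
\]
For $\mu=0$, the graph $f=kz(1-z)/b$ consists of equilibria. Over a neighborhood of $\{z\in[0,1],\ \delta=0,\ \nu\in[0,M]\}$, the transversal eigenvalue $-\lambda vb$ is bounded away from zero. By Fenichel's theorem \cite{F}, for small $|\mu|$ such a graph persists as a locally invariant graph $f=f(z,\delta,\nu,\mu)$, with any prescribed finite smoothness in all variables. Being a center manifold, it contains all nearby equilibria. Hence $f$ vanishes at $z=0$ and $z=1$.

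Taking $\mu=\nu\delta$, we obtain $f=z(1-z)(\omega+O(\delta))$, where the error is $O(\delta)$ in $C^6([0,1])$. The solution of $z'=f$, $z(0)=1/2$, solves (\ref{zode}) and satisfies $\ln\frac{z}{1-z}=\omega\xi+O(\delta|\xi|)$. The estimates follow by differentiating $z'=f$. \finish

We shall also use the affine function $G(U)\doteq E-E_*+p_*(v-1)$. By (\ref{tw}), along both profiles
\begin{equation}\label{G}
G(P^\pm)=u(u+\delta)-\frac{\nu\delta\theta'}{\lambda v}=O(\delta^2e^{-c|\xi|}).
\end{equation}
In particular $G(U_\pm)=0$.

\section{An approximate solution}\label{s3}

For $t\le0$ we use (\ref{bar-}). For $t\ge0$ we set
\begin{equation}\label{bar+}
\bar U\doteq P+P^\flat-U_++D,\qquad P(t,x)=P^+(x-\lambda_+t-x_0),
\end{equation}
where $D$ is the diffusion wave
\[
D\doteq\Big(\Gamma,\ \alpha\Gamma_x,\ \frac{p_+\Gamma}{\gamma-1}\Big),\qquad
\Gamma\doteq\frac{m}{\sqrt{1+\alpha t}}\exp\Big(\frac{-x^2}{4(1+\alpha t)}\Big),\qquad
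\alpha\doteq\frac{\nu\delta}{\gamma v_+}.
\]
Note that $\Gamma_t=\alpha\Gamma_{xx}$. The quantities $\bar\theta,\bar p,\bar S,\bar\sigma$ are computed from $\bar U$ by the same formulas as $\theta,p,S,\sigma$.

\begin{lemma}\label{l31}
One can choose $x_0=O(\delta)$ and $m=O(\delta^2)$, continuous in $\nu$, so that $\bar U(0+)-\bar U(0-)=\partial_xg$ with $\|g\|_2\le C\delta^2$. If $\nu=0$, then $x_0=m=0$ and $g=0$.
\end{lemma}

\pf By (\ref{G}),
\[
\int\big[G(\bar U(0+))-G(\bar U(0-))\big]dx=2\int\big[G(P^+)-G(P^-)\big]d\xi+2\sqrt\pi\Big(\frac{p_+}{\gamma-1}+p_*\Big)m .
\]
This vanishes for a unique $m=O(\delta^2)$, independent of $x_0$. Next,
\begin{align*}
\bar v(0-,x)-1&=\frac{\delta}{\lambda_-}\big[z^-(x)+z^-(-x)-1\big],\\
\bar v(0+,x)-1&=\frac{\delta}{\lambda_+}\big[z^+(x-x_0)+z^+(-x-x_0)-1\big]+\Gamma(0,x).
\end{align*}
Since $z_0(x)+z_0(-x)=1$, the integral of the difference equals $-2\delta x_0/\lambda_+$ plus a term $O(\delta^2)$ independent of $x_0$. It vanishes for a unique $x_0=O(\delta)$. The jump of $\bar u$ is odd, so it also has zero integral.

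By Lemma~\ref{l21}, the jumps of $\bar v$, $\bar u$, $G(\bar U)$ and of their first derivatives are $O(\delta^2e^{-c|x|})$. This gives the bound on $g$. If $\nu=0$, all three jumps vanish identically for $x_0=m=0$. \finish

\begin{lemma}\label{l32}
On each of the half lines $t\le0$ and $t\ge0$ there is a function $0<\rho(t)\le C$, with $\int\rho\,dt\le C$, for which the following holds.
\begin{itemize}
\item[{\bf (H1)}] For some $R=(R_1,R_2)$ with $\|R\|_2\le C\delta^2\rho$,
\[
\bar v_t=\bar u_x,\qquad \bar u_t+\bar\sigma_x=R_{1,x},\qquad
\bar E_t+\Big(\bar\sigma\bar u-\nu\delta\frac{\bar\theta_x}{\bar v}\Big)_x=R_{2,x}.
\]
\item[{\bf (H2)}] For $j=\pm1$ there are increasing functions $Z_j=Z_j(x-s_jt)$, with $s_j=j+O(\delta)$, $|Z_j|+Z_j'\le C$ and $|Z_j''|\le CZ_j'$, such that, setting $w\doteq Z_1'+Z_{-1}'+\rho$,
\[
(\bar u_x,\bar u_t,\bar\sigma_x,\bar\sigma_t)=\delta\sum_{j=\pm1}Z_j'\,(-1,j,-j,1)+O(\delta^2w+\delta\rho),\qquad |\bar u_{xx}|\le C\delta w .
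\]
\item[{\bf (H3)}] $|\bar U-U_*|+|\bar U_x|+|\bar U_{xx}|\le C\delta$ \ and \ $\sqrt\nu\,(|\bar U_x|+|\bar U_{xx}|)\le C\delta\sqrt w$.
\end{itemize}
One can take $\rho=e^{ct}$ for $t\le0$, and $\rho=e^{-ct}+\alpha(1+\alpha t)^{-5/4}$ for $t\ge0$.
\end{lemma}

\pf {\bf 1.} Write $\bar U=U_\pm+A_1+A_2+A_3$, where $A_1=P-U_\pm$, $A_2=A_1^\flat$, and $A_3=D$ (or $A_3=0$ for $t\le0$). The flux $\mathcal F[U]=(\sigma,\ \sigma u-\nu\delta\theta_x/v)$ is a smooth function of $(U,U_x)$. The interaction term
\[
I\doteq\mathcal F[\bar U]-\mathcal F[U_\pm]-\sum_i\big(\mathcal F[U_\pm+A_i]-\mathcal F[U_\pm]\big)
\]
vanishes if only one of the $A_i$ is present. Hence $I$ and its derivatives up to order two are bounded by sums of products of two different $A_i$, or of their derivatives.

Each such product is $O(\delta^2e^{-c(|x|+|t|)})$. Indeed, by symmetry we may take $x\ge0$. Then $A_2=O(\delta e^{-c(x+|t|)})$. The same bound holds for $A_1$ if $x\le|t|/2$, and for $A_3$ if $x\ge|t|/2$.

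\step{2} The two traveling waves are exact solutions. For $U_++D$ one has $v=v_++\Gamma$, $u=\alpha\Gamma_x$, $v_t=u_x$, and
\[
\sigma-p_+=-\frac{(\gamma-1)u^2+2\delta u_x}{2v}.
\]
Its two residuals are
\[
\alpha\Gamma_t+\sigma-p_+\qquad\text{and}\qquad
\frac{\gamma\alpha p_+}{\gamma-1}\,\frac{\Gamma\Gamma_x}{v}+(\sigma-p_+)u+\nu\delta\frac{uu_x}{v}.
\]
Both have $H^2$ norm at most $C\alpha|m|(1+\alpha t)^{-5/4}$. Adding $I$, we obtain (H1).

\step{3} A traveling wave with speed $s$ and $u_x=-\delta Z'$ satisfies $(u_x,u_t,\sigma_x,\sigma_t)=\delta Z'(-1,s,-s,s^2)$. This applies to $P$ and $P^\flat$, which move in opposite directions. The contributions of $I$ and $D$ to the derivatives in (H2) are $O(\delta^2\rho)$. Finally, (H3) follows from Lemma~\ref{l21} and from
\[
\nu(|D_x|+|D_{xx}|)^2\le C\delta^{-1}\alpha m^2(1+\alpha t)^{-2}\le C\delta^3\rho .
\]
\finish

\section{Energy estimates, uniform in the heat conductivity}\label{s4}

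By a solution of (\ref{RNS}) we mean one with $v,\theta>0$, such that $U-\bar U$ is continuous in time with values in $H^1$ (apart from the jump of $\bar U$ at $t=0$), and $u_x,\nu\theta_x\in L^2_{loc}(dt;H^1)$. We use the standard local theory: for data in this class there is a unique local solution, which can be continued as long as its $H^1$ norm stays bounded and $v,\theta$ stay uniformly positive. See \cite{AKM} for $\nu>0$ and \cite{GLWX,Li} for $\nu=0$. The energy identities below are justified in this class by mollification in $x$.

Suppose that $U-\bar U=\partial_x(\Phi,\Psi,\widetilde\Xi)$ with $(\Phi,\Psi,\widetilde\Xi)\in H^2$. By the conservation form of (\ref{RNS}) and (H1), this property persists in time. Set
\[
\Xi\doteq\widetilde\Xi-\bar u\Psi,\qquad Y\doteq(\Phi,\Psi,\Xi),\qquad
y=(\psi,q,\eta)\doteq\Big(u-\bar u,\ \ln\frac{p}{\bar p},\ S-\bar S\Big),
\]
and
\begin{equation}\label{zeta}
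\zeta\doteq\ln\frac{\theta}{\bar\theta}=\frac{\eta+(\gamma-1)q}{\gamma}.
\end{equation}
The size of the perturbation and its dissipation are measured by
\begin{align*}
N^2&\doteq\|Y\|^2+\|y\|_1^2,\\
d^2&\doteq\int w\big(|Y|^2+|y|^2+|y_x|^2\big)dx+\|\psi\|_2^2+\|q\|_1^2+\nu\|\zeta\|_2^2 .
\end{align*}
For small perturbations, $N$ is equivalent to $\|(\Phi,\Psi,\widetilde\Xi)\|_2$. Observe that, when $\nu=0$, the entropy enters $d$ only with the weight $w$.

\begin{lemma}\label{l41}
Let $\bar U$ satisfy {\bf (H1)--(H3)} on a time interval starting at $t_0$, and let $C_0>0$. If $\delta$ is small enough and $N(t_0)\le C_0\delta^2$, then the solution exists on the whole interval, and
\begin{equation}\label{main}
N(t)^2+\delta\int_{t_0}^td^2\,ds\le C\Big(N(t_0)+\delta^2\int_{t_0}^t\rho\,ds\Big)^2 .
\end{equation}
The constant $C$ does not depend on $C_0$.
\end{lemma}

\pf {\bf 1.} By continuation, it suffices to prove (\ref{main}) as long as $N\le\delta^{3/2}$. We have
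\begin{equation}\label{Xix}
\Phi_x=v-\bar v,\qquad \Psi_x=\psi,\qquad \Xi_x=\theta-\bar\theta-\bar u_x\Psi+\psi^2/2 .
\end{equation}
Sobolev's inequality and (\ref{zeta}) then give
\begin{equation}\label{basic}
\begin{gathered}
|Y|+|y|\le CN,\qquad |v-1|+|p-p_*|+|\bar\sigma-p_*|\le C\delta,\\
\|\psi_x\|_{L^\infty}+\|\sqrt w\,y\|_{L^\infty}+\sqrt\nu\,\|\zeta_x\|_{L^\infty}+\sqrt\nu\,\|y\|_1\le Cd .
\end{gathered}
\end{equation}
Moreover $|U_x|\le C(|\bar U_x|+|y_x|)$, and $|\bar u_x|+|\bar u_{xx}|\le C\delta w\le C\delta\sqrt w$. Error terms will be bounded by
\[
\RR\doteq\delta^{3/2}d^2+\rho N^2+\delta^2\rho N .
\]
Note that $Nd^2\le\RR$. We use the weight $a\doteq1+\sqrt\delta\,(Z_1-Z_{-1})$, for which
\begin{equation}\label{a}
a_x=\sqrt\delta\sum_jjZ_j',\qquad a_t=-\sqrt\delta\sum_j\big(1+O(\delta)\big)Z_j' .
\end{equation}

\step{2} We first derive the equations for $y$. Define
\[
f_1\doteq\Big(\frac1v-1\Big)\psi_x+\Big(\frac1v-\frac1{\bar v}\Big)\bar u_x,\qquad
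f_2\doteq\frac q\gamma-\bar p\,(e^q-1)+\delta f_1 .
\]
By (\ref{basic}), and since $\|v_x\psi_x\|\le C(\delta+N)d$, we have
\begin{equation}\label{f}
\sigma-\bar\sigma=\frac q\gamma-\delta\psi_x-f_2,\qquad \|f_1\|_1\le C\delta d,\qquad \|f_2\|_1\le C\delta\|q\|_1+C\delta^2d .
\end{equation}
We now use (\ref{ent}), the relation $\ln p=S-\gamma\ln v+\text{const}$, and the identity
\[
\frac1\theta\Big(\frac{\theta_x}{v}\Big)_x=\frac1v\big[(\ln\theta)_{xx}+(\ln\theta)_x(\ln p)_x\big].
\]
They yield
\begin{equation}\label{y}
\psi_t+\frac{q_x}{\gamma}=(\delta\psi_x+f_2-R_1)_x,\qquad q_t+\gamma\psi_x=h-\gamma f_1,\qquad \eta_t=h,
\end{equation}
where
\begin{align*}
h&=\frac{\nu\delta}{v}(\zeta_{xx}+h_1)+h_2+r,\qquad r=\frac{\bar uR_{1,x}-R_{2,x}}{\bar\theta},\qquad
h_2=\delta\Big(\frac{u_x^2}{v\theta}-\frac{\bar u_x^2}{\bar v\bar\theta}\Big),\\
h_1&=(\ln\theta)_x(\ln p)_x-\frac v{\bar v}(\ln\bar\theta)_x(\ln\bar p)_x+\Big(1-\frac v{\bar v}\Big)(\ln\bar\theta)_{xx}.
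\end{align*}
Here $\|r\|_1\le C\delta^2\rho$. The other terms satisfy the pointwise bounds
\begin{align}
|h_1|&\le C(|\bar U_x|+|\bar U_{xx}|)(|y|+|y_x|)+|\zeta_xq_x|,\notag\\
|h_2|&\le C\delta\psi_x^2+C\delta^2w(|\psi_x|+|y|),\label{h2}\\
|h_{2,x}|&\le C\delta\big(|\psi_x\psi_{xx}|+\psi_x^2(1+|y_x|)\big)+C\delta^2w(|\psi_{xx}|+|y|+|y_x|).\notag
\end{align}
In the last line we used $\delta^2w|\psi_x||y_x|\le(\delta\psi_x^2+\delta^3w^2)|y_x|$. By (\ref{basic}) and (H3) it follows that
\begin{equation}\label{h}
\begin{gathered}
\sqrt\nu\,\|h_1\|\le C\delta d,\qquad \nu\int|\Psi h_1|\,dx\le C\delta d^2,\qquad \|h_2\|\le C\delta^2d,\\
\int\big[(|\Psi|+|y|)|h_2|+|y_x||h_{2,x}|\big]dx\le C\delta^2d^2 .
\end{gathered}
\end{equation}
For example, $\int|y_x\psi_x\psi_{xx}|\,dx\le\|y_x\|\,\|\psi_x\|_{L^\infty}\|\psi_{xx}\|\le CNd^2$. In particular, $\|h-r\|\le C\delta d$.

\step{3} Next we estimate $Y$. Integrating the momentum equation gives $\Psi_t=-(\sigma-\bar\sigma)-R_1$. We multiply this equation by the exact specific volume $v$ and use
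\[
v(\sigma-\bar\sigma)=(\gamma-1)(\theta-\bar\theta)-\delta\psi_x-\bar\sigma\Phi_x .
\]
In this way no quadratic term containing the undamped entropy appears. With $J\doteq\theta_x/v-\bar\theta_x/\bar v$, the integrated system reads
\begin{align*}
\Phi_t-\Psi_x&=0,\\
v\Psi_t+(\gamma-1)(\Xi_x+\bar u_x\Psi)-\bar\sigma\Phi_x&=\delta\psi_x+\tfrac{\gamma-1}{2}\psi^2-vR_1,\\
\Xi_t+\bar\sigma\Psi_x+\bar u_t\Psi&=\nu\delta J-(\sigma-\bar\sigma)\psi+\bar uR_1-R_2 .
\end{align*}
Set
\[
\mathcal H\doteq\frac12\Big(\bar\sigma\Phi^2+v\Psi^2+\frac{\gamma-1}{\bar\sigma}\Xi^2\Big),\qquad \Pi\doteq(\gamma-1)\Xi-\bar\sigma\Phi .
\]
Since $v_t=\bar u_x+\psi_x$, we obtain
\begin{equation}\label{H}
\begin{aligned}
\mathcal H_t+(\Pi\Psi)_x={}&Q+\delta\Psi\psi_x+\tfrac12\psi_x\Psi^2+\tfrac{\gamma-1}{2}\Psi\psi^2-v\Psi R_1\\
&+\frac{(\gamma-1)\Xi}{\bar\sigma}\big[\nu\delta J-(\sigma-\bar\sigma)\psi+\bar uR_1-R_2\big],
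\end{aligned}
\end{equation}
where
\[
Q=\Big(\frac32-\gamma\Big)\bar u_x\Psi^2+\frac{\bar\sigma_t}{2}\Big(\Phi^2-\frac{\gamma-1}{\bar\sigma^2}\Xi^2\Big)-\bar\sigma_x\Phi\Psi-\frac{\gamma-1}{\bar\sigma}\bar u_t\Xi\Psi .
\]
By (H2) and (\ref{a}),
\[
\int\big(aQ+a_t\mathcal H+a_x\Pi\Psi\big)dx=\sum_j\int Z_j'\Big(\delta Q_j-\frac{\sqrt\delta}{2}T_j\Big)dx+O(\RR),
\]
with the constant coefficient forms
\begin{align*}
T_j&=\tfrac1\gamma(\Phi+j\Psi)^2+\tfrac{\gamma-1}{\gamma}(\gamma\Xi-j\Psi)^2,\\
Q_j&=(\gamma-\tfrac32)\Psi^2+\tfrac12\Phi^2-\tfrac{\gamma-1}{2}\gamma^2\Xi^2+j\Phi\Psi-j\gamma(\gamma-1)\Xi\Psi .
\end{align*}
On the line where $T_j=0$ one finds $Q_j=-k\Psi^2$. Therefore $Q_j\le-c|Y|^2+CT_j$, and for small $\delta$
\[
\delta Q_j-\tfrac12\sqrt\delta\,T_j\le-c\delta|Y|^2 .
\]

We turn to the other terms in (\ref{H}), multiplied by $a$. Integrating by parts,
\[
\delta\int a\Psi\psi_x\,dx=-\delta\|\psi\|^2+O(\RR),\qquad
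\int a\psi_x\Psi^2dx=-\int(2a\Psi\psi^2+a_x\psi\Psi^2)dx=O(Nd^2).
\]
Since $\|\sigma-\bar\sigma\|\le Cd$, the two remaining cubic terms are $O(Nd^2)$. The terms with $R$ are $O(\delta^2\rho N)$. For the heat flux, write $J=(\theta-\bar\theta)_x/v+\bar\theta_x(1/v-1/\bar v)$. Then
\[
\nu\delta\int\frac{a\Xi J}{\bar\sigma}dx=-\nu\delta\int\frac{a\,\Xi_x(\theta-\bar\theta)}{\bar\sigma v}dx
+O\Big(\nu\delta\int|\Xi||y|\big(\sqrt\delta\,w+|\bar U_x|+|y_x|\big)dx\Big).
\]
By (H3) and (\ref{basic}), the last term is $O\big((\delta^{3/2}+\delta^2+\delta N)d^2\big)$. By (\ref{Xix}), the first one is at most $-c\nu\delta\|\zeta\|^2+C\delta^2d^2$. Altogether, $\E_0\doteq\int a\mathcal H\,dx$ satisfies
\begin{equation}\label{E0}
\E_0'+c\delta d_0^2\le C\RR,\qquad d_0^2\doteq\int w|Y|^2dx+\|\psi\|^2+\nu\|\zeta\|^2 .
\end{equation}

\step{4} To recover dissipation of the pressure, let $\E_1\doteq\int(v\Psi q+\psi q_x)\,dx$. The second equation in (\ref{y}) can be written as $vq_t=-\gamma\psi_x+\gamma\bar u_x\Phi_x/\bar v+vh$. Hence
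\[
\frac d{dt}\int v\Psi q\,dx=\int\Big[u_x\Psi q-vq(\sigma-\bar\sigma+R_1)+\Psi\Big(-\gamma\psi_x+\frac{\gamma\bar u_x\Phi_x}{\bar v}+vh\Big)\Big]dx .
\]
We use (\ref{f}), (\ref{h}) and $\int\Psi\zeta_{xx}\,dx=-\int\psi\zeta_x\,dx$. The right hand side then equals
$\gamma\|\psi\|^2-\gamma^{-1}\|q\|^2+O(\delta d^2+\delta^2\rho N)$. Similarly,
\[
\frac d{dt}\int\psi q_x\,dx=\int(\psi_tq_x-\psi_xq_t)\,dx=\gamma\|\psi_x\|^2-\gamma^{-1}\|q_x\|^2+O(\delta d^2+\delta^2\rho N).
\]
Since $\|\psi\|_1^2\le C\|\psi\|\,\|\psi\|_2\le Cd_0d$, we conclude that
\begin{equation}\label{E1}
\delta\E_1'+\frac\delta\gamma\|q\|_1^2\le C\delta d_0d+C\RR .
\end{equation}

\step{5} It remains to estimate $y$ and $y_x$. Let
\[
H(y)\doteq\frac12\Big(\gamma^2\psi^2+q^2+\frac{\eta^2}{\gamma-1}\Big),\qquad \E_2\doteq\int a\big(H(y)+H(y_x)\big)dx .
\]
For $i=0,1$, denote $\partial_x^i$ by a superscript $(i)$. By (\ref{y}) and (\ref{zeta}),
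\[
H(y^{(i)})_t+\big(\gamma\psi^{(i)}q^{(i)}\big)_x
=\gamma^2\psi^{(i)}(\delta\psi_x+f_2-R_1)^{(i)}_x-\gamma q^{(i)}f_1^{(i)}+\frac{\gamma}{\gamma-1}\zeta^{(i)}h^{(i)} .
\]
Multiply by $a$ and integrate. Up to $O(\RR)$, the derivatives of the weight contribute
\[
-\frac{\sqrt\delta}{2}\sum_j\int Z_j'\Big[\big(\gamma\psi^{(i)}-jq^{(i)}\big)^2+\frac{(\eta^{(i)})^2}{\gamma-1}\Big]dx
\le-c\delta\sum_j\int Z_j'|y^{(i)}|^2dx+C\delta\|q^{(i)}\|^2 .
\]
After one integration by parts in the terms containing $\delta\psi_x+f_2$, the bounds (\ref{f}) show that these terms and the one with $f_1$ contribute
\[
-\gamma^2\delta\|\psi_x^{(i)}\|^2+O\big(\delta d\|q\|_1+\RR\big).
\]
The terms with $R_1$ and $r$ are $O(\delta^2\rho N)$. Those with $h_2$ are $O(\delta^2d^2)$, by (\ref{h}). Finally, since $a/v=1+O(\sqrt\delta)$ and $a_x=O(\sqrt\delta)$, the heat conduction terms are
\begin{align*}
\nu\delta\int\frac{a\zeta}{v}(\zeta_{xx}+h_1)\,dx&=-\nu\delta\|\zeta_x\|^2+O(\RR)&&(i=0),\\
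-\nu\delta\int\frac{(a\zeta_x)_x}{v}(\zeta_{xx}+h_1)\,dx&=-\nu\delta\|\zeta_{xx}\|^2+O(\RR)&&(i=1).
\end{align*}
The negative terms found in this step control all of $\delta d^2$, except for parts bounded by $C\delta(d_0^2+\|q\|_1^2+\rho N^2)$. By Young's inequality,
\begin{equation}\label{E2}
\E_2'+c\delta d^2\le C\delta\big(d_0^2+\|q\|_1^2\big)+C\RR .
\end{equation}

\step{6} Set $\E\doteq K_0\E_0+K_1\delta\E_1+\E_2$. First choose $K_1$ so that (\ref{E1}) absorbs the term $\|q\|_1^2$ in (\ref{E2}). Then apply Young's inequality to $d_0d$, and choose $K_0$ so that (\ref{E0}) absorbs all multiples of $d_0^2$. Neither constant depends on $\delta$ or $\nu$. For small $\delta$, the functional $\E$ is equivalent to $N^2$ and the term $\delta^{3/2}d^2$ in $\RR$ is absorbed as well. Thus
\[
\E'+c\delta d^2\le C\rho\big(\E+\delta^2\sqrt\E\big).
\]
Since $\int\rho\,dt\le C$, Gronwall's inequality yields (\ref{main}). \finish

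\section{Proof of Theorem~\ref{t1}}\label{s5}

\subsection{The eternal solution.}\label{s51}

{\bf 1.} Consider a solution with $N(t_0)\le\delta^2$ at some $t_0<0$. We apply Lemma~\ref{l41} on $[t_0,0]$, then Lemma~\ref{l31}, and then Lemma~\ref{l41} on $[0,\infty)$. The solution is global, and
\begin{equation}\label{glob}
N(t)\le C\big(N(t_0)+\delta^2e^{ct}\big)\quad\text{for }t\le0,\qquad
\sup_{t\ge t_0}N^2+\delta\int_{t_0}^\infty d^2\,dt\le C\delta^4 .
\end{equation}
By (A2), this applies to $U^\ve$ when $\ve$ is small.

\step{2} Let $U_n$ be solutions with parameters $\nu_n\to\nu$, starting at times $t_n\to-\infty$ with $N(t_n)\to0$. For example, take $U_n(t_n)=\bar U(t_n)$. By (\ref{glob}), uniformly in time, $U_n$ is bounded in $H^1_{loc}$ and $\partial_tU_n$ is bounded in $H^{-1}_{loc}$. Hence a subsequence converges locally uniformly on $\R^2$.

The fluxes in (\ref{RNS}) are affine in $U_x$, so the limit solves (\ref{RNS}). The bounds (\ref{glob}) pass to the limit by weak lower semicontinuity. Together with the equations, they show that the limit is a solution in the sense of Section~\ref{s4}, and that it satisfies (\ref{past}).

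\step{3} To prove uniqueness, let $U$ and $\widehat U$ both satisfy (\ref{past}). Letting $t_0\to-\infty$ in (\ref{glob}), we find for $t\le0$
\begin{equation}\label{dec}
N(t)+\widehat N(t)\le C\delta^2e^{ct},\qquad \int_{-\infty}^0(d^2+\widehat d^{\,2})\,dt\le C\delta^3 .
\end{equation}
Set $B\doteq\delta+d+\widehat d$. Then $|u_x|+|\widehat u_x|+\sqrt\nu\,|\widehat\theta_x|\le CB$. The difference $X=(v-\widehat v,\ u-\widehat u,\ \theta-\widehat\theta)$ solves
\begin{gather*}
X_{1,t}=X_{2,x},\qquad X_{2,t}+\big((\gamma-1)X_3-p_*X_1\big)_x=\Big(\frac{\delta X_{2,x}}{v}+F_1\Big)_x,\\
X_{3,t}+p_*X_{2,x}=\nu\delta\Big(\frac{X_{3,x}}{v}+F_2\Big)_x+F_3,
\end{gather*}
where
\begin{gather*}
|F_1|\le C\delta(1+B)|X|,\qquad \sqrt\nu\,|F_2|\le CB|X|,\\
|F_3|\le C\delta(1+B)|X_{2,x}|+C(B+\delta B^2)|X| .
\end{gather*}
Let $\mathcal X\doteq\int(p_*X_1^2+X_2^2+X_3^2/\theta_*)\,dx$. In $\mathcal X'$ the first order terms cancel, because $p_*=(\gamma-1)\theta_*$. Absorbing $X_{2,x}$ and $X_{3,x}$ into the dissipation, we obtain
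\[
\mathcal X'\le C(B+\delta B^2)\,\mathcal X\le C\Big(\delta+\frac{d^2+\widehat d^{\,2}}{\delta}\Big)\mathcal X .
\]
By (\ref{dec}), $\mathcal X(t)\le Ce^{C\delta(t-s)}e^{2cs}$ for $s<t\le0$. If $\delta$ is small, the right hand side vanishes as $s\to-\infty$. Hence $U=\widehat U$ for $t\le0$, and then for all $t$.

This defines $W^\nu$, which is mirror symmetric by uniqueness. Step 2, applied to sequences $U^{\ve_n}$, gives $U^\ve\to W^\nu$ and completes the proof of (i).

\subsection{The entropy layer.}\label{s52}

{\bf 1.} Now let $\nu=0$ and $U=W^0$. Then $\rho=e^{-c|t|}$ and $\eta_t=h_2+r$. Since the speeds $s_j$ are bounded away from zero, $\int w(t,x)\,dt\le C$ for every $x$. By (\ref{h2}) and (\ref{basic}), $|h_2|\le C(d^2+\sqrt w\,d)$. Therefore
\[
\sup_x\int_T^\infty|\eta_t|\,dt\le C\int_T^\infty(d^2+\rho)\,dt+C\Big(\int_T^\infty d^2\,dt\Big)^{1/2}\to0\qquad\text{as }T\to\infty .
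\]
Thus $\eta(t,\cdot)$ converges uniformly to a function $\Sigma$, which lies in $H^1$ by (\ref{glob}).

The function $\|\psi\|^2+\|q\|^2$ is integrable in time. By (\ref{y}), its derivative is $O(d^2+\rho)$, hence also integrable. So this function tends to zero. By the $H^1$ bound, $\psi$ and $q$ tend to zero uniformly. Since $x_0=m=0$, we obtain (\ref{scat}).

\step{2} Integrating (\ref{ent}) along a particle path gives
\[
S_++\Sigma(x)-S_-=\delta\int_{-\infty}^{\infty}\frac{u_x^2}{v\theta}(t,x)\,dt .
\]
Here $v\theta=\theta_*+O(\delta)$. Since $z_0'$ is even, for $\pm t>0$ we have
\[
u_x=-\delta\big[z_0'(x-\lambda_\pm t)+z_0'(x+\lambda_\pm t)\big]+\psi_x .
\]
Moreover $|\lambda_\pm|=1+O(\delta)$, while (\ref{glob}) gives $\int\|\psi_x\|_{L^\infty}^2dt\le C\delta^3$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{gain}
S_++\Sigma(x)-S_-=\frac{\delta^3}{\theta_*}\int\big[z_0'(x-s)+z_0'(x+s)\big]^2ds+O(\delta^{7/2}),
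\end{equation}
uniformly in $x$. To compute the integral, recall that $z_0'(\xi)=\frac k4\cosh^{-2}(k\xi/2)$. Differentiating twice the identity $\int[1-\tanh s\,\tanh(s+\ell)]\,ds=2\ell\coth\ell$, one finds
\[
\int\frac{ds}{\cosh^2s\,\cosh^2(s+\ell)}=\frac43F(\ell).
\]
Hence the integral in (\ref{gain}) equals $\frac k3(1+F(kx))$. Letting $x\to\infty$, we obtain the stated value of $S_+-S_-$. Subtracting it yields (\ref{layer}).

\step{3} By symmetry $\Phi$ is odd, so $\Phi(t,x)=\int_0^x(v-\bar v)\,dx'$. As $t\to\infty$, this converges locally uniformly to $\int_0^x(v_\infty-v_+)\,dx'$. By (\ref{glob}) the limit lies in $H^1(\R)$, and therefore vanishes at infinity. This is (\ref{zero}). \finish

\section{Proof of Theorem~\ref{t2}}\label{s6}

We write $U=U^\ve$. By (\ref{glob}) and the definition of $\bar U$,
\begin{equation}\label{unif}
\|U(t)-U_0(t)\|+\|U_x(t)\|\le C\delta\qquad\text{for all }t\ge-L .
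\end{equation}
Undoing the rescaling proves (i). In the rest of this section constants may also depend on $\delta$. Notice that $\nu L=\delta\kappa/\ve^2$.

\subsection{Heat conduction above the threshold.}

In proving (ii) we may assume $\nu L\ge1$. It suffices to treat the case where $K$ lies in an open subset of $\{t>-1\}$ on which $U_0$ equals a constant state $U_c$. Choose a smooth cutoff $\chi$ with compact support in this open set and equal to one on $K$. Put $\chi_L(t,x)=\chi(t/L,x/L)$.

The relative entropy
\[
\mathcal B\doteq\tfrac12(u-u_c)^2+\theta-\theta_c+p_c(v-v_c)-\theta_c(S-S_c)
\]
is equivalent to $|U-U_c|^2$. By (\ref{RNS}) and (\ref{ent}),
\begin{equation}\label{B}
\mathcal B_t+\Big[(\sigma-p_c)(u-u_c)-\nu\delta\Big(1-\frac{\theta_c}{\theta}\Big)\frac{\theta_x}{v}\Big]_x\le0 .
\end{equation}
On the support of $\chi_L$, the traveling waves differ from their end states by $O(e^{-cL})$. Furthermore,
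\[
\nu\int\|y\|_1^2\,dt\le C,\qquad \int_0^{CL}\|D\|_1^2\,dt\le C\int_0^{CL}\frac{dt}{\sqrt{1+\alpha t}}\le C\sqrt{L/\nu}.
\]
Multiplying (\ref{B}) by $\chi_L^2$ and integrating, we thus obtain
\[
\sup_t\|\chi_L(U-U_c)\|^2\le\frac CL\iint_{\operatorname{supp}\chi_L}\big(|U-U_c|^2+|U_x|^2\big)dx\,dt
\le\frac CL\Big(\frac1\nu+\sqrt{\frac L\nu}\Big)\le\frac{C}{\sqrt{\nu L}} .
\]
The inequality $\|f\|_{L^\infty}^2\le\|f\|\,\|f_x\|$ and (\ref{unif}) now give (ii).

\subsection{Heat conduction at or below the threshold.}

{\bf 1.} Assume $\nu L\to\delta\Lambda<\infty$, so that $\nu\to0$. On the cone $\mathcal C=\{t\ge1,\ |x|\le t/2\}$, the function $\bar U$ differs from $U_++D$ by $O(e^{-ct})$, together with its derivatives. The state $U_++D$ has velocity $\alpha\Gamma_x$ and pressure $p_+-\frac{(\gamma-1)\alpha^2\Gamma_x^2}{2(v_++\Gamma)}$. Since $\alpha\iint(\Gamma_x^2+\Gamma_{xx}^2)\,dx\,dt\le C$, the bound (\ref{glob}) gives
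\begin{equation}\label{cone}
\iint_{\mathcal C}\big(u^2+u_x^2+(p-p_+)^2+p_x^2+\nu\theta_x^2\big)dx\,dt\le C .
\end{equation}

\step{2} We need to show that the viscous heating at late times is small, uniformly in $\ve$. For this purpose we use an energy which vanishes on every stationary layer with pressure $p_+$. Set
\[
\widehat v\doteq v\Big(\frac p{p_+}\Big)^{1/\gamma}=v_+e^{(S-S_+)/\gamma},\qquad
\varpi\doteq\Big(\frac{p_+}{p}\Big)^{1-1/\gamma},\qquad
\mathcal A\doteq E+p_+v-\frac{\gamma p_+}{\gamma-1}\widehat v .
\]
Then
\[
\mathcal A=\frac{u^2}{2}+\frac{p_+v}{\gamma-1}\Big[\frac p{p_+}-1-\gamma\Big(\Big(\frac p{p_+}\Big)^{1/\gamma}-1\Big)\Big]
\]
is equivalent to $u^2+(p-p_+)^2$. By (\ref{ent}),
\begin{equation}\label{vhat}
\frac{\gamma p_+}{\gamma-1}\widehat v_t=\varpi\Big[\delta\frac{u_x^2}{v}+\nu\delta\Big(\frac{\theta_x}{v}\Big)_x\Big],
\end{equation}
and therefore
\[
\mathcal A_t+\Big[(\sigma-p_+)u+\nu\delta(\varpi-1)\frac{\theta_x}{v}\Big]_x+\delta\varpi\frac{u_x^2}{v}=\nu\delta\frac{\varpi_x\theta_x}{v}.
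\]
By (\ref{cone}), both $\mathcal A$ and the flux are bounded in $L^1(\mathcal C)$, and the right hand side is $O(\sqrt\nu)$ in $L^1(\mathcal C)$. Given $T\ge2$, we multiply by a nonnegative cutoff supported in $\mathcal C\cap\{t\ge T/2\}$, equal to one for $t\ge T$, $|x|\le t/4$, and with gradient $O(1/T)$. This yields
\begin{equation}\label{tail}
\sup_{t\ge T}\int_{|x|\le t/4}\big(u^2+(p-p_+)^2\big)dx+\int_T^\infty\!\!\int_{|x|\le t/4}u_x^2\,dx\,dt\le C\Big(\frac1T+\sqrt\nu\Big).
\end{equation}
In view of (\ref{unif}), it follows that $(u,p)(Lt,x)\to(0,p_+)$, locally uniformly for $t>0$.

\step{3} It remains to find the limit of $V^\ve(t,x)\doteq\widehat v(Lt,x)$. Let $\varphi\in C_c^\infty(\R)$, and take $T$ so large that its support lies in $[-T/4,T/4]$. Since $\varpi\theta=p_+\widehat v/(\gamma-1)$, on this support
\[
(\varphi\varpi)_x\frac{\theta_x}{v}=\frac{p_+}{\gamma-1}\varphi'\,(\ln\widehat v)_x+O\big((|p-p_+|+|p_x|)(1+|\theta_x|)\big).
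\]
By (\ref{unif}) and (\ref{cone}), the error has integral $O(\sqrt L)$ over $[T,Lt]\times\operatorname{supp}\varphi$, for bounded $t$. Testing (\ref{vhat}) with $\varphi$ and using (\ref{tail}), we obtain
\begin{equation}\label{weak}
\int\varphi\,\big[V^\ve(t,x)-\widehat v(T,x)\big]dx=\frac{\nu\delta L}{\gamma}\int_{T/L}^t\!\int\varphi''\ln V^\ve\,dx\,ds
+O\Big(\frac1T+\sqrt\nu+\nu\sqrt L\Big).
\end{equation}
The constant in the error term is independent of $T$ and $\ve$, and $\nu\sqrt L\to0$.

The functions $V^\ve$ are uniformly H\"older continuous in $x$. By (\ref{weak}), their averages against test functions are asymptotically equicontinuous for $t>0$. Hence every sequence $\ve\to0$ has a subsequence along which $V^\ve$ converges, locally uniformly for $t>0$, to a uniformly positive function $V$. By (\ref{unif}), $V-v_+$ is bounded in $H^1$.

By Theorem~\ref{t1}, $\widehat v(T,\cdot)$ tends to $v_\infty$ locally uniformly if we first let $\ve\to0$ and then $T\to\infty$. Taking limits in this order in (\ref{weak}), we find
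\begin{equation}\label{Vint}
V(t,\cdot)-v_\infty=\frac{\Lambda\delta^2}{\gamma}\,\partial_x^2\int_0^t\ln V\,ds .
\end{equation}
This is the weak form of (\ref{logd}).

\step{4} If $V_1,V_2$ are two such solutions, set $\Omega\doteq\int_0^t\ln(V_1/V_2)\,ds$. Then
\[
0\le\int(V_1-V_2)\ln\frac{V_1}{V_2}\,dx=-\frac{\Lambda\delta^2}{2\gamma}\,\frac d{dt}\|\Omega_x\|^2 .
\]
Since $\Omega(0)=0$, an integration in time gives $V_1=V_2$. Hence the whole family converges, and (iii) is proved.

Finally, (\ref{Vint}) and the $H^1$ bound imply $V(t,0)\to v_\infty(0)$ as $t\to0$, and $v_\infty(0)>v_+$ by (\ref{layer}). If $\kappa/\ve^2$ does not tend to infinity, then (iii) applies along a subsequence. For small $t>0$ it gives
\[
\theta_\ve(t,0)\to\frac{p_+V(t,0)}{\gamma-1}>\theta_+\,,
\]
so convergence fails at a point of the wall where $U_0$ is locally constant. The converse implication is (ii). \finish

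\section{Collision of two shocks of different strengths}\label{s7}

We now take $\kappa=0$ and drop the symmetry. Fix $0<\beta\le1$, and allow constants to depend on $\beta$. Let $U_0$ be the Euler solution on the whole line in which two shocks advance into the state $U_-$ and meet at the origin. The one coming from the right has velocity jump $\delta$, and the one coming from the left has velocity jump $\beta\delta$.

By Glimm's interaction estimate \cite{D}, the outgoing wave strengths differ from the incoming ones by $O(\delta^2)$. Hence, for small $\delta$, the solution at $t>0$ consists of two shocks and a contact discontinuity of size $O(\delta^2)$ at $x=0$. Call $U_l,U_r$ the states on the two sides of the contact. Let $U_\ve$ be the solution of (\ref{NS}) whose data at $t=-1$ are the superposition of the two incoming viscous profiles, centered at the shocks.

\begin{theorem}\label{t3}
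For $\delta$ small, $U_\ve$ is global and $\sup_{t\ge-1}\|U_\ve(t)-U_0(t)\|_{L^2}\le C\sqrt{\delta\ve}$. The rescaled functions (\ref{resc}) converge locally uniformly to an eternal solution. As $t\to\infty$, its entropy converges to a function $S_\infty$ with $S_\infty(-\infty)=S_l$, $S_\infty(+\infty)=S_r$, and
\begin{equation}\label{uneq}
S_\infty(x)=\max\{S_l,S_r\}+\frac{2\beta^2\delta^3}{\theta_*}\int z_0'(x+s)\,z_0'\big(\beta(x-s)\big)\,ds+O(\delta^{7/2}).
\end{equation}
In particular, $\liminf_{\ve\to0}S_\ve(t,0)\ge\max\{S_l,S_r\}+c\delta^3$ for every $t>0$.
\end{theorem}

\pf {\bf 1.} Along any traveling wave with $\nu=0$, the computation in Section~\ref{s2} shows that $v$ and $\sigma$ are affine in $u$, that $E$ is quadratic in $u$, and that $\delta u'$ is a quadratic polynomial in $u$ with leading coefficient $k$. If the velocity jump is $b\delta$, it follows that $u'=-\delta Z'$ with $Z(\xi)=b\,z_0(b\xi)$. The profile equals its left state plus $[U]\,z_0(b\xi)+O(\delta^2e^{-c|\xi|})$, where $[U]$ is the jump.

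\step{2} For $t\le0$, let $\bar U$ be the superposition of the incoming profiles. For $t\ge0$, set
\[
\bar U\doteq\big(P_{-1}(x-s_{-1}t-x_{-1})-U_l\big)+\big(P_1(x-s_1t-x_1)-U_r\big)+U^c(x).
\]
Here $P_{\pm1}$ are the outgoing profiles. The function $U^c$ has the velocity and pressure common to $U_l$ and $U_r$, and specific volume $v_l+(v_r-v_l)z_0(x)+me^{-x^2/4}$. It is an exact stationary solution.

When $x_{\pm1}=m=0$, the jump of $\bar U$ at $t=0$ and its derivative are $O(\delta^2e^{-c|x|})$, by step 1 and the interaction estimate. The three parameters add to the integral of this jump the vector
\[
-x_{-1}[U]_{-1}-x_1[U]_1+2\sqrt\pi\,m\,\big(1,\ 0,\ p_l/(\gamma-1)\big).
\]
Up to $O(\delta)$, the vectors $[U]_{\pm1}/\delta$ and $(1,0,p_l/(\gamma-1))$ form a basis of eigenvectors of the Euler system. We can therefore cancel the integral with $x_{\pm1}=O(\delta)$ and $m=O(\delta^2)$. The jump is then of the form $\partial_xg$ with $\|g\|_2\le C\delta^2$.

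All the superposed waves are exact solutions, and they separate with speeds of order one. Steps 1 and 3 in the proof of Lemma~\ref{l32} thus give (H1)--(H3) with $\rho=e^{-c|t|}$. In step 1 one expands around $U_-$ for $t\le0$, and for $t\ge0$ around $U_r$ on $\{x\ge0\}$ and around $U_l$ on $\{x\le0\}$. The two expansions give the same residual, because $U_l$ and $U_r$ have the same flux.

\step{3} Symmetry was not used in Lemma~\ref{l41}, in the existence and uniqueness argument of Section~\ref{s51}, or in the proof that $\eta$ converges. We obtain the global solutions, the $L^2$ bound, the eternal limit, and a final entropy with $S_\infty-S(U^c)\in H^1$. As in (\ref{gain}),
\[
S_\infty(x)-S_-=\frac{\delta^3}{\theta_*}\int\big(Z_1'+Z_{-1}'\big)^2dt+O(\delta^{7/2}).
\]
Changing variables separately for $t<0$ and $t>0$, we see that the two squares contribute $\frac k6(1+\beta^3)+O(\delta)$ to the integral. The product $Z_1'Z_{-1}'$ is $O(e^{-c(|x|+|t|)})$, so in this term the speeds, shifts and strengths can be replaced by their leading values with an error $O(\delta)$. Letting $x\to\pm\infty$ shows that both $S_l$ and $S_r$ equal $S_-+\frac{k(1+\beta^3)}{6\theta_*}\delta^3+O(\delta^{7/2})$. This proves (\ref{uneq}).

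By (\ref{ent}) the entropy increases along particle paths. Hence $S_\ve(t,0)\ge S^\ve(T,0)$ whenever $Lt\ge T$. Letting $\ve\to0$ and then $T\to\infty$, we obtain the last statement. \finish

\end{document}
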